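\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath}

\newtheorem*{areathm}{Area Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\MM}{\mathcal M}
\newcommand{\II}{\mathcal I}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\GG}{\mathcal G}
\newcommand{\eps}{\epsilon}
\newcommand{\sm}{\setminus}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\ext}{\operatorname{ext}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Almost every complex quadratic polynomial is hyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}

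\begin{abstract}
We prove that $f_c:z\mapsto z^2+c$ is hyperbolic for Lebesgue almost every
$c\in\C$. In particular, the boundary of the Mandelbrot set has zero area.
The new point is that the infinitely renormalizable parameters form a null
set. No a priori bounds and no restrictions on the combinatorics are assumed.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the quadratic family
$$
   f_c:z\mapsto z^2+c,\qquad c\in\C,
$$
and its connectedness locus, the Mandelbrot set $\MM$. The map $f_c$ is
{\it hyperbolic} if its critical orbit converges to an attracting cycle or
to infinity.

The non-hyperbolic parameters are expected to be exceptional in two ways:
they should be combinatorially rigid, and they should have zero area.
Both statements are known for at most finitely renormalizable maps.
Rigidity is due to Yoccoz, and to Avila, Kahn, Lyubich and Shen \cite{AKLS}
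in higher degree. The area statement is due to Shishikura and Lyubich, and to
Avila, Lyubich and Shen in higher degree. We use it in the following form
\cite[Theorem 1.3]{ALS}: {\it for almost every $c\in\C$, the map $f_c$ is
hyperbolic or infinitely renormalizable.}

This leaves the set $\II$ of infinitely renormalizable parameters. Lyubich
\cite{L2} proved that its real slice has zero length. In the complex plane,
$\II$ has been studied mainly through a priori bounds, which are available
for special classes of combinatorics, see \cite{L1,DL,KKL}. The survey
\cite{D} records $\area\partial\MM=0$ as a conjecture, and suggests that
it is likely to require the hyperbolicity of the molecule renormalization.
Recall that $\partial\MM$ has Hausdorff dimension two \cite{S}, and that
quadratic Julia sets can have positive area \cite{BC}.

\begin{areathm}
The set $\II$ has zero area. Hence $f_c$ is hyperbolic for almost every
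$c\in\C$, and $\partial\MM$ has zero area.
\end{areathm}

Let us say that a parameter $c$ {\it has holes} if there are disks
$D(a_i,\varrho_i)$ of hyperbolic parameters with $\varrho_i\to0$ and
$|a_i-c|=O(\varrho_i)$. Such a parameter is not a density point of $\II$.

Let $c\in\II$. All cycles of $f_c$ are repelling, and the critical point is
recurrent with infinite orbit. We call $f_c$ {\it uniformly repelling} if
\begin{equation}\label{R}
   |\rho|\ge 1+\eps_0\quad\text{for the multiplier $\rho$ of every cycle},
\end{equation}
with some $\eps_0>0$. Let $n(r)$ be the least $n\ge1$ with $|f_c^n(0)|<r$.
We say that $f_c$ has {\it bounded returns} if
\begin{equation}\label{B}
   r\,|Df_c^{\,n(r)-1}(c)|\le C_0\quad\text{for all } 0<r\le 1,
\end{equation}
with some $C_0$. We prove three statements about $c\in\II$.
\begin{enumerate}
\item If $f_c$ is not uniformly repelling, then $c$ has holes
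(Theorem \ref{neutral}).
\item If $f_c$ is uniformly repelling and does not have bounded returns, then
$c$ has holes (Theorem \ref{unbounded}).
\item The remaining parameters form a null set (Theorem \ref{bounded}).
\end{enumerate}

Renormalization moduli play no role in the proof. They are replaced by the
fact that $f^n$ has at most $n$ finite critical values, so that most of any
$n$ disjoint disks see very few of them. The counting lemma that expresses this
is a variant of a lemma of Benjamini and Schramm \cite{BS}.

Several other ideas come from earlier work. The use of cancellation in the
push-forward of quadratic differentials goes back to Thurston, and for double
poles to Epstein \cite{E} and Levin \cite{Le}. The comparison of hyperbolic
areas before and after adding a puncture is due to Zihao Ye; see Petersen
\cite{P} and Lim \cite{Li} for accounts of it and for its first applications
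to infinitely renormalizable maps. Lower bounds for derivatives in the spirit
of \S\ref{expansion}, with a subexponential loss, were obtained by Levin,
Przytycki and Shen \cite{LPS}. Backward contraction and the construction of
nice domains in \S\ref{closing} are due to Rivera-Letelier \cite{R}. The
perturbation made there produces pseudo-conjugacies in the sense of
\cite{AKLS}, and is related to the connecting lemma of \cite{R}. The
cancellation in \S\ref{bdd} is a form of McMullen's uniform twisting
\cite{McM}.

The paper is organized as follows. In \S\ref{counting} we count critical
values, and in \S\ref{almost neutral} we treat almost neutral cycles. The
dynamical estimates for uniformly repelling maps are proved in
\S\ref{expansion}. They are transferred to the parameter plane in
\S\ref{closing} and \S\ref{bdd}, where the proof of the Area Theorem is
completed.

\medskip
{\bf Notation and conventions.}
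$D(x,r)$ is an open disk, $B_r=D(0,r)$ and $\D=B_1$. If $D$ is a disk, $tD$
is the concentric disk with $t$ times the radius.
We write $f=f_c$, $v=c$, $x_j=f^j(x)$, $c_j=f^j(0)$, and
$\Lambda_j=|Df^{j-1}(v)|$.
A {\it pullback} of a set is a component of its preimage under an iterate.
We denote by $\rho_X$ the density of the hyperbolic metric, of curvature $-1$,
on each component of an open set $X$.
A family of sets has {\it bounded overlap} if each point lies in boundedly
many of them.

The letters $C$ and $\kappa$ stand for large and small positive constants that
may change from line to line; $\lesssim$ and $\asymp$ have the usual meaning.
Many proofs start from a sequence of counterexamples. We suppress its index and
pass to subsequences freely; $o(1)$, ``$\to$'' and ``bounded'' refer to that
sequence.

\section{Counting critical values}\label{counting}

\begin{lemma}\label{sparse}
Consider a sequence of configurations, each consisting of a finite set
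$V\subset\C$ and of $n$ disks $D(x_i,r_i)$ with bounded overlap. Assume that
$|V|=O(n)$. Then one can mark at least $9n/10$ of the indices so that, for any
choice of marked indices $i$, every local Hausdorff limit of $(V-x_i)/r_i$ has
zero length. If $|V|=o(n)$, these limits contain at most one point.
\end{lemma}

\begin{proof}
Enumerate $V$ so that each point $p$ is as far as possible from the preceding
ones, and let $\ell(p)$ be this distance ($\ell=\infty$ for the first point).
The points with $\ell\ge t$ form a $t$-net of $V$. For $l\ge m\ge2$ let
$N_i(m,l)$ be the number of $p\in V$ with
$$
 |p-x_i|\le2^mr_i,\qquad 2^{-l}r_i\le\ell(p)\le2^mr_i .
$$
Then $V\cap D(x_i,2^{m-2}r_i)$ is covered by $N_i(m,l)+1$ disks of radius
$2^{-l}r_i$. A given $p$ is counted by $O(4^m)$ indices for each dyadic size of
$r_i$, so $\sum_iN_i(m,l)\lesssim4^ml|V|$. By Markov's inequality, at least
$9n/10$ indices satisfy $N_i(m,l)\lesssim8^ml^3|V|/n$ for all $l\ge m\ge2$.
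Both assertions follow.
\end{proof}

A closed set of zero length has connected complement, and it misses almost
every circle with a given center.

\begin{lemma}\label{continuation}
Consider a sequence of polynomials $F$ that converges near some point to a
non-constant map. Assume that their critical values lie in sets converging to
a closed set $V_\infty\subset\C$ of zero length. Then the corresponding local
inverse branches $G$ converge along every path in $\C\sm V_\infty$. Moreover:
\begin{enumerate}
\item Suppose that for every closed path in $\C\sm V_\infty$, the branches $G$
eventually return to themselves along it. (This holds if $G\to\id$.) Then $F$
converges on $\C$ to an affine map.
\item If $V_\infty\subset\{b\}$, then $F$ converges on $\C$ to a map
$b+\alpha(z-a)^m$ or $b+\alpha e^{\beta z}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Inverse branches are univalent on disks free of critical values, so the first
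assertion follows from the Koebe Theorem. Distinct branches on a disk have
disjoint images, so two branches with the same limit eventually coincide. This
justifies the remark in (1).

Suppose that $G$ first closes up after $m$ turns along large circles
$\partial B_R$ that miss $V_\infty$. Then $F$ maps a Jordan curve onto
$\partial B_R$ with degree $m$, so it maps the inside of this curve properly
onto $B_R$. These domains exhaust $\C$ as $R\to\infty$, since the annuli between
them have large moduli. So $F$ converges to a polynomial of degree $m$.
This gives (1), and the first alternative in (2). If $V_\infty=\{b\}$ and $G$
does not close up after a bounded number of turns, then the limit of
$G(b+e^w)$ is univalent on $\C$, hence affine. This gives the second
alternative.
\end{proof}

\section{Almost neutral cycles}\label{almost neutral}

\begin{thm}\label{neutral}
If all cycles of $f_c$ are repelling, but $f_c$ is not uniformly repelling,
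then $c$ has holes.
\end{thm}

We first show that multipliers can approach a root of unity only tangentially.

\begin{lemma}\label{horodisk}
Let all cycles of $f$ be repelling, and fix $k\ge1$. For any sequence of cycles
with multipliers $\rho$ such that $\lambda=\rho^k\to1$, we have
$|\lambda|-1=O(|\lambda-1|^2)$.
\end{lemma}

\begin{proof}
Suppose that $\Re\frac{\lambda+1}{\lambda-1}=\frac{|\lambda|^2-1}{|\lambda-1|^2}
\to\infty$. Let $n$ be the period, $F=f^{kn}$ and $Y=F-\id$. Let $\Omega$ be the
set of $z$ such that $\sup_{D(z,r)}|Y|<r/100$ for some $r>0$. It is open and
bounded, it contains the cycle, and $|Y'|\le1/100$ on its closure. Let $\Omega'$
be the union of the components that meet the cycle.

For $z\in\partial\Omega'$ there is a largest $r=r(z)>0$ with
$\sup_{D(z,r)}|Y|\le r/10$. Since $z\notin\Omega$, we have
$\sup_{D(z,r/2)}|Y|\ge r/200$. By compactness, $|Y|\gtrsim r$ on some circle
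about $z$ of radius between $r/4$ and $r/2$. By the Besicovitch Theorem we can
cover $\partial\Omega'$ by finitely many disks $D(z,r(z)/4)$ with bounded
overlap, say $M$ of them. Add to $\Omega'$ the insides of the corresponding
circles, and integrate $(F'+1)/Y$ over the boundary of the resulting region.
The integral is $O(M)$. All residues have positive real part, so
$n\Re\frac{\lambda+1}{\lambda-1}\lesssim M$. Thus $kn=o(M)$.

By Lemmas \ref{sparse} and \ref{continuation}(2), after one of the disks
$D(z,r(z))$ is rescaled to $\D$, the maps $F$ converge on $\C$ to a map
$F_\infty$ of power or exponential type. If $F_\infty$ were affine, then
$|F_\infty'-1|\le1/100$, contradicting the maximality of $r(z)$. So the
components of $\{|F_\infty'-1|\le1/10\}$ are bounded. Hence the component of
$\Omega'$ adjacent to $z$ stays bounded, and so does some point of the cycle.
Integrating $(F'+1)/Y$ over a fixed large circle shows that
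$\Re\frac{\lambda+1}{\lambda-1}$ is bounded, a contradiction.
\end{proof}

We identify a function $q$ with the differential $q\,dz^2$, and $|q|$ with the
corresponding area form. Thus $f_*q(w)=\sum_{f(z)=w}q(z)/f'(z)^2$. Levin
\cite[Theorem 1]{Le} showed that for a cycle $\{a_j\}$ with multiplier
$\rho\ne0,1$ there are numbers $b_j$ such that
\begin{equation}\label{levin}
 A-f_*A=\frac{\rho'(c)}{\rho(c)}\,\frac1{z-c},\qquad\text{where }
 A=\sum_j\Big(\frac1{(z-a_j)^2}+\frac{b_j}{z-a_j}\Big).
\end{equation}
Call a cycle of period $n$ with $|\rho|\ge1$, $\rho\ne1$, {\it exceptional} if
$\rho'(c)=0$, or if $f_c$ also has a cycle of period $n$ with multiplier
$\pm1/2$.

\begin{prop}\label{exceptional}
Let $|\omega|=1$. There is no sequence of parameters and exceptional cycles with
$\rho\to\omega$ such that either
\begin{enumerate}
\item[(i)] $\omega$ is not a root of unity, or
\item[(ii)] $\omega^k=1$ for some $k$, $\rho\ne\omega$, and
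$|\rho|-1=o(|\rho-\omega|)$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose there is one. In case (i) put $k=1$. Let $N=kn$, $F=f^N$, $Y=F-\id$,
$\lambda=\rho^k$ and $L=\lambda-1$.

\smallskip
{\it Step 1: an invariant differential.}
The multiplier of an attracting cycle has non-zero derivative. So \eqref{levin}
provides a rational $q$ with $f_*q=q$ and $q(\infty)=0$ that has double poles
with leading coefficient $1$ at the points $a_j$. Its only other possible poles
are double poles on the attracting cycle. Comparing expansions at infinity in
$f_*q=q$, we get $q=O(z^{-3})$.

Consider the non-negative measure $\EE=F_*|q|-|q|$. Integrate it over the
complement of small disks about the poles. The pullback of the disk about
$F(a)$ at a pole $a$ is smaller by the factor $|F'(a)|$, and so
$$
   \EE(\C)\le2\pi n\log|\lambda| ,
$$
the contribution of the attracting cycle being non-positive. For an inverse
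branch $G$ of $F$, the function $h=G^*q/q$ satisfies
\begin{equation}\label{defect}
   (|h|+|1-h|-1)\,|q|\le\EE .
\end{equation}

\smallskip
{\it Step 2: a typical point of the cycle.}
Let $r_j$ be the largest radius such that the functions $(z-a_j)^2q$ and
$Y/(L(z-a_j))$ differ from $1$ by at most $1/2$ on $D(a_j,r_j)$. The disks
$D(a_j,r_j/2)$ are disjoint. The rational function $R=(q')^2/q^3$ has degree
$O(n)$ and is unchanged by affine changes of the coordinate. Let $V$ consist of
the critical values of $F$, the zeros and poles of $q$, and
$R^{-1}\{0,1,\infty\}$. Then $|V|=O(n)$.

We choose $j$, and rescale $D(a_j,r_j)$ to $\D$, so that:
\begin{enumerate}
\item[(a)] $V$ converges to a set $V_\infty$ of zero length;
\item[(b)] $\EE(K)=O(\log|\lambda|)$ for each compact
$K\subset B_{1/2}\cup(\C\sm V_\infty)$;
\item[(c)] there are boundedly many points of $V$ for which $a_j$ is one of the
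two nearest points of the cycle.
\end{enumerate}
Each property holds for at least $9n/10$ indices. For (a) this is Lemma
\ref{sparse}, and for (b) and (c) it is Markov's inequality. In (b) we use that
for each $l$, the sets of points within $2^lr_j$ of $a_j$ and at least
$2^{-l}r_j$ away from the cycle have overlap bounded in terms of $l$.

By Montel's Theorem, $R$ converges on $\C\sm V_\infty$. The limit is finite,
since $R$ is bounded on $B_{1/2}$. As $R=4((q^{-1/2})')^2$, it follows that $q$
converges on $\C\sm V_\infty$ to a holomorphic function without zeros. Let $G$
be the inverse branch of $F$ that fixes $0$.

\smallskip
{\it Step 3: case {\rm(i)}.}
By \eqref{defect} and (b), the limit of $h$ near $0$ is real, so it equals
$h(0)=1$. By analytic continuation, $G^*q/q\to1$ along every path that avoids
$V_\infty$ together with its limiting $G$-image. Any path can be perturbed to
have this property. Two distinct branches with $G^*q/q\to1$ on the same disk
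would contradict (b). So Lemma \ref{continuation}(1) applies, and
$F\to\omega z$ on $\C$.

The limit of $q$ is invariant under this irrational rotation, so it is
$z^{-2}$. All poles of $q$ are fixed by $F$, so eventually $0$ is the only pole
in $B_3$. Thus $z^2q$ and $Y/(Lz)$ tend to $1$ on $B_2$. This contradicts the
maximality of $r_j$.

\smallskip
{\it Step 4: the limiting vector field in case {\rm(ii)}.}
Now $L\to0$ and $\log|\lambda|=o(|L|)$. By Lemma \ref{continuation}(1),
$F\to\id$ on $\C$. By \eqref{defect} and (b), the negative part of $\Re(1-h)$
has integral $o(|L|)$ on compact subsets of $B_{1/2}\cup(\C\sm V_\infty)$. Since
$h(0)=1$, the mean value and Harnack inequalities give $h=1+o(|L|)$ there.

The function $T(z)=\int_z^{G(z)}\sqrt q$ satisfies $T(0)=-\log\lambda$ and
$T'=(\sqrt h-1)\sqrt q$. So $T/L\to-1$ along every path in $\C\sm V_\infty$.
This means that
$$
   \phi:=qY^2/L^2\to1
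$$
on $\C\sm V_\infty$. But $\phi$ is a polynomial. By the Maximum Principle,
$\phi\to1$ on $\C$, and $Y/L$ converges to an entire function $X$. Any zero of
$Y$ in a bounded region is a pole of $q$ with multiplier close to $1$, so it is
a point of our cycle. Hence $X'=1$ at every zero of $X$. Also $R\to4(X')^2$,
and $X$ is not affine, by the maximality of $r_j$.

If $0$ were the only zero of $X$, then by (c) the function $X'$ would take the
values $0$ and $1/2$ finitely often. By Picard's Theorem $X$ would be a
polynomial with a single simple zero, which we have excluded.

Let $b\ne0$ be a zero of $X$. It is a limit of points $a_{j+l}$ with $0<l<n$.
Put $g=f^l$. All iterates $f^i$, $i\le N$, are univalent on disks that exhaust
$\C$. So, uniformly in $i$, they are asymptotically affine on compact sets, and
\begin{equation}\label{equivariance}
   Y\circ f^i=f^i\circ F-f^i=(1+o(1))\,Df^i\cdot Y,\qquad F'\circ f^i\to1 .
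\end{equation}
If $g'(0)$ tended to $0$ or $\infty$, then \eqref{equivariance} would force $X$
to be affine. So $g$ tends to an affine map that preserves the vector field
$X$. If this map were not a translation, its fixed point would be a simple zero
of $X$, and $g$ would fix a point of the cycle. Hence $g\to z+b$.

Thus every zero of $X$ is a period, and we may assume that the zeros form the
group $b\Z$. By (c), $X'$ takes the values $0$ and $1/2$ finitely often in a
period strip. By Picard's Theorem, $X$ is a Laurent polynomial in
$e^{2\pi iz/b}$. So $X$ tends to infinity at one end of the strip. Fix $z$ near
that end, with $[z,z+b]\cap V_\infty=\emptyset$. Then
\begin{equation}\label{periods}
   \int_z^{z+b}\frac{dw}X=0,\qquad \int_z^{z+b}\frac{dX}X=2\pi im,\quad m\ne0 .
\end{equation}

\smallskip
{\it Step 5: the contradiction in case {\rm(ii)}.}
Let $\gamma=[z,g(z)]$. The chain
\begin{equation}\label{chain}
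   \Gamma=\sum_{0\le i<N}f^i(\gamma)-\sum_{0\le i<l}f^i([z,F(z)])
\end{equation}
is closed. Since $q=f^i_*q$, the differential $(f^i\circ G)^*q-G^*q$ is a sum of
pullbacks of $q$ by inverse branches of $F$ other than $G$. So its modulus is at
most $F_*|q|-|G^*q|$, which tends to $0$ in $L^1$ near $\gamma$. Hence
$(f^i)^*q/q\to1$ near $\gamma$, uniformly in $i\le N$.

With \eqref{equivariance}, this shows that $\phi\to1$ and $F'\to1$ uniformly on
$\Gamma$. The same is then true in all bounded complementary components of
$\Gamma$. So all zeros of $Y$ in these components are points of our cycle,
where $Y'=L$. Therefore
$$
   \int_\Gamma\frac{L-Y'}Y\,dw=0 .
$$
On the other hand, by \eqref{equivariance} and \eqref{periods}, each
$f^i(\gamma)$ contributes $-2\pi im+o(1)$ to this integral, and each
$f^i([z,F(z)])$ contributes $o(1)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{neutral}]
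Take cycles of $f_c$ with multipliers $\rho\to\omega$, $|\omega|=1$. Their
periods $n$ tend to infinity. Put $t=|\rho-\omega|^{3/2}$ if $\omega$ is a root
of unity, and $t=(|\rho|-1)^{1/2}$ otherwise. By Lemma \ref{horodisk},
$|\rho|-1=O(t^{4/3})$. Let $\Delta=D(\rho/|\rho|,t)$. By Proposition
\ref{exceptional}, eventually no exceptional cycle has multiplier in $\Delta$.

The multiplier is a proper function on the curve of cycles of period $n$, and
it is unramified over $\Delta$. So the parameter is a holomorphic function
$\psi:\Delta\to\C$ of the multiplier, with $\psi'\ne0$ and $\psi(\rho)=c$. On
$\Delta\cap\D$ it agrees with the inverse multiplier map $\psi_H:\D\to H$ of a
hyperbolic component, which is univalent. By the definition of exceptional
cycles, $\psi$ omits the two values $\psi_H(\pm1/2)$.

Normalize these values to be $0$ and $1$. At the point $(1-t/2)\rho/|\rho|$, the
Koebe Theorem gives $|\psi|\lesssim t^{-2}$ and $|\psi'|\gtrsim t$. By
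Schottky's Theorem, $|\psi'|\le t^{-C}$ on $\frac34\Delta$. By Harnack's
inequality, $|\psi''/\psi'|\lesssim t^{-1}\log(1/t)$ on $\frac12\Delta$. Hence
$\psi$ is asymptotically affine on $D(\rho/|\rho|,t^{5/4})$. This disk contains
$\rho$, and about half of it is mapped into $H$. So $H$ contains a disk whose
radius is comparable to its distance from $c$. The radii tend to $0$, because
the components $H$ are disjoint.
\end{proof}

\section{Expansion for uniformly repelling maps}\label{expansion}

From now on $c\in\II$ and \eqref{R} holds. Constants may depend on $\eps_0$, but
not otherwise on $c$.

\subsection{Iterates stay away from the identity}

\begin{prop}\label{identity}
There is $\eta>0$ such that $\sup_{D(x,r)}|f^k-\id|\ge\eta r$ for every $k\ge1$
and every disk $D(x,r)$.
\end{prop}

\begin{proof}
Fix $\vartheta<\min(\eps_0,1)$ and let $Z_k=\{|Df^k-1|<\vartheta\}$. The
components of $Z_k$ are simply connected, and $f^k$ has no fixed point in
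$\overline{Z_k}$. For $x\in Z_k$ put
$$
  r_k(x)=\dist(x,\partial Z_k),\qquad \beta_k(x)=|f^k(x)-x|/r_k(x).
$$
Each $\beta_k$ has a positive minimum. If the proposition fails, there is a
sequence of pairs $(k,x)$ such that $\beta=\beta_k(x)\to0$ and $\beta_j\ge\beta$
everywhere, for all $j\le k$. Let $F=f^k$, $Y=F-\id$, $r=r_k(x)$ and
$D=D(x,r)$.

The functions $Y/r$ are bounded and have no zeros on $D$, so they tend to $0$
on $\frac34D$ by the Hurwitz Theorem. By minimality, $|Y|\ge|Y(x)|/2$ on
$\frac12D$. Hence $Y(z)/Y(x)=1+O(|z-x|/r)$ near $x$. The maps $f^i$, $i\le k$,
are univalent on $D$, so \eqref{equivariance} holds on $\frac12D$. It gives
$r_k(x_i)\gtrsim r|Df^i(x)|$, and minimality gives the opposite inequality.

Fix a small $\eps>0$. We claim that the disks $D(x_i,\eps r_k(x_i))$,
$0\le i<k$, have bounded overlap. Suppose that the disks with indices $i<i+j$
meet. Then their radii are comparable, so $|Df^j(x_i)|\asymp1$. Applying
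$f^{k-i}$ we get $|x_{k+j}-x_k|\lesssim\eps r$. It follows that
$|x_j-x|\lesssim\eps r$, and hence that $|Df^j(x)|\asymp1$.

For $z\in\eps D$ form the closed chain \eqref{chain}, with $N=k$, $l=j$ and
$\gamma=[z,f^j(z)]$. It lies in $Z_k$, so the integral of $1/Y$ over it
vanishes. By \eqref{equivariance}, this reads
$$
   k\,(1+O(\eps))\,\frac{f^j(z)-z}{Y(x)}=j\,(1+O(\eps)).
$$
Thus $|f^j-\id|\le2(j/k)\beta r$ on $\eps D$. Hence $r_j(x)\ge\eps r/2$ and
$\beta_j(x)\le4j\beta/(\eps k)$. By minimality $j\ge\eps k/4$, and the claim
follows.

Now apply Lemmas \ref{sparse} and \ref{continuation}(1) to these disks and the
critical values of $F$. For a suitable $i$, after $D(x_i,r_k(x_i))$ is rescaled
to $\D$, we have $F\to\id$ on $\C$. This contradicts the definition of
$r_k(x_i)$.
\end{proof}

\begin{cor}\label{finite}
\begin{enumerate}
\item Fix a compact family of univalent maps of $\D$, and affine coordinates in
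the source and in the target. Then only boundedly many iterates of $f$ belong to
the family, with a bound independent of the coordinates. The same holds for
inverse branches along one backward orbit.
\item There are $K$ and $\kappa>0$ such that, if an inverse branch $g$ of $f^k$,
$k\ge1$, is univalent on $D(x,Kt)$ and $|g(x)-x|\le t$, then
$|g'(x)|\le1-\kappa$.
\end{enumerate}
\end{cor}

\begin{proof}
In (1), two nearby members would give an iterate close to the identity. If (2)
failed, we would get an attracting cycle or an affine limit with slope of
modulus at least $1$. A translation is excluded by Proposition \ref{identity},
and any other such limit by \eqref{R}.
\end{proof}

We will also use a trivial version of (2): if $g$ is univalent on
$D(x,\kappa t)$ and $|g(x)-x|\le t$, then $|g'(x)|\lesssim1/\kappa$, since there
are no attracting cycles.

\subsection{Adding a puncture}

For a hyperbolic open set $X\subset\C$ let
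$u=u_X=\log(\rho_{X\sm\{v\}}/\rho_X)$. Away from $v$ it satisfies
$\Delta u=e^{2u}-1$, where $\Delta$ is the hyperbolic Laplacian. The measure
$\nu=\rho^2_{X\sm\{v\}}-\rho_X^2$ has mass at most $2\pi$. This is Gauss--Bonnet
when $\C\sm X$ is finite, and follows from Fatou's Lemma in general.

By the Schwarz Lemma, $u(y)$ lies between two positive functions of the
hyperbolic distance from $y$ to $v$, both tending to $0$ at infinity. So if
$u(y)$ is small, then $v$ is far from $y$, and by Harnack's inequality
$u\le C(R)u(y)$ on the ball of radius $R$ about $y$.

\begin{lemma}\label{paths}
Let $f^{-1}(X_j)\subset X_{j-1}$ for $a<j\le b$, and let $y_j\in X_j$ be an
orbit with $\sum_{a<j\le b}u_{X_j}(y_j)=\eps\le\eps(R)$. Then any path in $X_b$
of length at most $R$ that starts at $y_b$ can be pulled back along the orbit.
Its length element grows at most by the factor $1+C(R)\eps$. For $j>a$, the
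distance in $X_j$ from the pulled-back path to $v$ tends to infinity as
$\eps\to0$.
\end{lemma}

\begin{proof}
The map $f$ is a covering over $X_j\sm\{v\}$. So the step from $j$ to $j-1$
multiplies the length element by at most $\exp u_{X_j}$. As long as the length
is at most $2R$, this is at most $\exp(C(2R)u_{X_j}(y_j))$.
\end{proof}

The next lemma says that $v$ has little effect on a puncture $x$, provided $x$
has little effect on $v$.

\begin{lemma}\label{reciprocity}
There is $\eps_1>0$ with the following property. Let $x\ne v$ be points of $X$,
$s=\dist(x,\partial X)$, $X'=X\sm\{x\}$ and $w=\log(\rho_{X'}/\rho_X)$. If
$w(v)\le\eps_1$, then $v\notin D(x,2\eps_1s)$, and $u_{X'}\lesssim w(v)$ on
$D(x,\eps_1s)\sm\{x\}$.
\end{lemma}

\begin{proof}
Near $x$ we have $\rho_X\lesssim1/s$ and
$\rho_{X'}(z)\gtrsim(|z-x|\log(s/|z-x|))^{-1}$. So $w\ge1$ on $D(x,2\eps s)$ for
a small absolute $\eps$. Let $\GG$ be the Green function of $2-\Delta$ on $X'$,
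and let $|y-x|=\eps s$. The injectivity radius at $y$ is bounded below, so
$\GG(\cdot,y)\lesssim1$ on $\partial D(x,2\eps s)$. On $X'$ we have
$\Delta w=1-e^{-2w}\le2w$. By the Maximum Principle, $\GG(v,y)\lesssim w(v)$.
In particular $v$ is far from $y$ if $w(v)$ is small.

Outside the unit ball about $v$, the function $u_{X'}$ is bounded and satisfies
$\Delta u_{X'}\ge2u_{X'}$. On the boundary of this ball, $\GG(\cdot,v)\gtrsim1$.
So $u_{X'}(y)\lesssim\GG(y,v)\lesssim w(v)$. The bound extends to the punctured
disk, where $u_{X'}$ is bounded and subharmonic. Take $\eps_1\le\eps$ small.
\end{proof}

We apply this in the following setting. Let $x_1,\dots,x_n$ be distinct
consecutive points of an orbit, lying outside a closed discrete set $A_0$. Put
$$
 A_j=A_0\cup\{x_1,\dots,x_j\},\quad X_j=\C\sm A_j,\quad
 s_j=\dist(x_j,A_{j-1}),\quad w_j=\log\frac{\rho_{X_j}(v)}{\rho_{X_{j-1}}(v)}.
$$
Assume that $f(A_0)\subset A_1$, that $\dist(v,A_n)\ge\delta^2$, and that
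$A_0\cap D(v,K\delta^2)$ contains two points at least $\delta^2$ apart. Then the
sum of the $w_j$ telescopes, and
\begin{equation}\label{telescope}
   \sum_jw_j\le C(K).
\end{equation}

\begin{lemma}\label{cells}
For $1\le a<b\le n$, the inverse branch taking $x_b$ to $x_a$ is univalent on
$D(x_b,\kappa s_b)$, and $s_b\le Cs_a|Df^{b-a}(x_a)|$. The constants depend only
on $K$.

If $\sum_{a<j\le b}w_j$ is small, the branch is univalent on $D(x_b,s_b/2)$. In
that case the pullbacks $y_j$ of any point $y_b\ne x_b$ of $D(x_b,\kappa s_b)$
satisfy $u_{X_j}(y_j)\lesssim w_j$.
\end{lemma}

\begin{proof}
The pullback of $D(x_b,s_b)$ at time $j$ misses $A_{j-1}$. So, by the Koebe
Theorem, a definite radius of univalence implies the inequality for $s_b$.

We prove the second part by backward induction on $j$. Suppose that the branch
down to time $j$ is univalent on $D(x_b,s_b/2)$. Then it maps
$D(x_b,\kappa s_b)$ into $D(x_j,\eps_1s_j)$. By Lemma \ref{reciprocity}, this
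image misses $v$, and $u_{X_j}(y_j)\lesssim w_j$. The rest of $D(x_b,s_b/2)$ is
at bounded distance in $X_b$ from a point $y_b$ with $|y_b-x_b|=\kappa s_b/2$.
So its image misses $v$ by Lemma \ref{paths}, and the induction continues.

In general, \eqref{telescope} lets us split the time interval into boundedly
many pieces, each of which has a small sum or consists of one step. For one
step we use $s_j\lesssim|x_j-v|$.
\end{proof}

\subsection{Returns do not contract}

We will obtain invariant sets from the following observation. The Green
function of $f$ is subharmonic, it does not vanish identically on any disk, and
it doubles under $f$. So {\it every circle contains a point whose forward orbit
stays outside the disk that it bounds}, namely a point where the Green function
is maximal.

\begin{prop}\label{koebe}
For every $K\ge1$ there is $\kappa>0$ with the following property. Let
$|x_j|\ge\delta$ for $0\le j<n$, and $|x_n|\le K\delta$.
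\begin{enumerate}
\item If $|x_0|\le K\delta$, then $|Df^n(x_0)|\ge\kappa$.
\item The pullbacks of $D(x_n,\kappa\delta)$ along the orbit miss
$B_{\delta/2}$. In particular, they are univalent.
\end{enumerate}
\end{prop}

\begin{proof}
Part (2) follows from (1), applied with $\delta/2$. Indeed, pull back a segment
that starts at $x_n$, and stop when one of its pullbacks first reaches
$\partial B_{\delta/2}$. That pullback crosses $B_\delta\sm B_{\delta/2}$, so the
segment has length $\gtrsim\delta$.

Suppose that (1) fails along a sequence. Let $A_0$ be the union of the orbits of
two points given by the observation above, on the circles of radii
$4K^2\delta^2$ and $8K^2\delta^2$ about $v$. Then $A_0$ misses $B_{2K\delta}$.
After an arbitrarily small change of $x_0$, $\delta$ and $K$, we are in the
setting of Lemma \ref{cells}. With $\sigma_j=|Df^j(x_0)|$, it gives
$s_j\lesssim\delta\sigma_j$. For those $j\ge1$ with $x_j\in B_{2K\delta}$ put
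$$
   \tau_j=\frac{\delta\sigma_j}{2K\delta-|x_j|}.
$$
Call $b$ a {\it record} if $\tau_b<\tau_a$ for all $a<b$. By assumption
$\tau_n\to0$.

Let $b$ be a record with $\tau_b\to0$, fix $L\ge2$, and let $D=D(x_b,Ls_b)$. The
radius of $D$ is negligible compared with its distance to
$\partial B_{2K\delta}$. So every $x_a\in D$ with $a<b$ satisfies
$\sigma_a\ge(1-o(1))\sigma_b$. It also satisfies $\sigma_a\le CL\sigma_b$, by
Lemma \ref{cells} and the absence of attracting cycles. By Corollary
\ref{finite}(1), $D$ contains boundedly many points of $A_b$.

In particular, the point of $A_{b-1}$ nearest to $x_b$ is some $x_a$ with
$\tau_a\le C\tau_b$. So small consecutive records differ by a bounded factor.
For records whose values differ by a large enough factor, the intervals $(a,b]$
are disjoint. By \eqref{telescope} we can choose the record $b$ so that
$$
   \tau_b\to0\qquad\text{and}\qquad\sum_{a<j\le b}w_j\to0 .
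$$

We claim that for each fixed $L$, the branch from $x_b$ to $x_a$ is eventually
univalent on $D$. Increasing $L$, we may assume that $\partial D$ is at distance
$\gtrsim s_b$ from $A_b$. Suppose that for some $j\in(a,b]$ the pullback of
$\overline D$ at time $j$ contains $v$, and take the largest such $j$. The
branch $g$ from time $b$ to time $j$ is univalent on $\overline D$. Let
$g(p)=v$.

For fixed $\eta>0$, the points of $\overline D$ at distance at least $\eta s_b$
from $A_b$ lie at bounded distance in $X_b$ from the point $y_b$ of Lemma
\ref{cells}. By Lemma \ref{paths}, $g$ maps them outside $D(v,\delta^2/2)$.
Hence $\dist(p,A_b)=o(s_b)$, so $p$ is well inside $D$. Letting $\eta\to0$, we
also get $|g'(p)|s_b/\delta^2\to\infty$. Thus $g(D)\supset f(B_{3K\delta})$, and
an iterate of $f$ maps $B_{3K\delta}$ into $D\subset B_{2K\delta}$. This gives an
attracting cycle, and the claim follows.

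The derivative of the branch from $x_b$ to $x_a$ has modulus
$\sigma_a/\sigma_b\ge1-o(1)$, and $|x_a-x_b|=s_b$. So the claim contradicts
Corollary \ref{finite}(2).
\end{proof}

\subsection{Deep entries expand}

\begin{prop}\label{deep}
For every $K$ and $M$ there is $\eta>0$ with the following property. If
$|x_j|\ge\delta$ for $0\le j<n$, $|x_n|\le K\delta$, and $\delta\le\eta|x_0|$,
then
$$
   |Df^n(x_0)|\ge M\delta/|x_0| .
$$
\end{prop}

\begin{proof}
Suppose that this fails along a sequence with $\delta/|x_0|\to0$. By Proposition
\ref{koebe}(2), there is a disk $U=D(x_0,\kappa|x_0|)$ such that $f^n$ maps $2U$
univalently into $B_{2K\delta}$. Let $U_j=f^j(U)$. We will enlarge one of these
disks to a set of huge hyperbolic area that follows the same orbit, and then see
that so much area cannot be lost.

\smallskip
{\it Step 1: the metrics.}
Let $\delta_i=2^{-i}|x_0|$, let $t_i$ be the first entry time of $x_0$ to
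$B_{\delta_i}$, and let $X^i$ be the open set of points whose orbits meet
$B_{\delta_i}$. Then $f^{-1}(X^i)\subset X^i$. The complement of $X^i$ contains
two opposite points on each circle $\partial B_t$ with $t\ge\delta_i$, so
\begin{equation}\label{density}
   \rho_{X^i}(z)\gtrsim1/\max(|z|,\delta_i).
\end{equation}
Let $a^i(j)$ be the hyperbolic area of $U_j$ in $X^i$. It is bounded, since
$f^j(2U)\subset X^i$. Proposition \ref{koebe}(2) gives
$|Df^{t_l}(x_0)|\gtrsim\delta_l/|x_0|$. So there is a constant $a_0>0$ with
$a^i(t_l)\ge a_0$ for $1\le l\le i$.

We may assume that every $a^i(t_l)$ converges along our sequence. The limits
increase with $i$. Let $I\to\infty$ so slowly that for each $l$, the limit of
$a^I(t_l)$ is the supremum over $i$ of these limits. Put $X=X^I$ and $a=a^I$,
and let $\nu$ be the measure associated with $X$. Then
\begin{equation}\label{loss}
   a(j-1)\le a(j)+\nu(U_j).
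\end{equation}

\smallskip
{\it Step 2: the orbit is almost isometric.}
The right side of \eqref{loss} is the area of $U_j$ in $X\sm\{v\}$, and
$f^j(2U)$ misses $v$. If several disks $U_j$ for which this area is at least
$a_0/2$ share a point, then they have comparable Euclidean sizes. By Corollary
\ref{finite}(1), such disks have bounded overlap. So the sum of $\nu(U_j)$ over
them is bounded.

Therefore, given $\eps>0$, the following holds for all large $l$, for each fixed
$l'>l$, and far enough along the sequence. The part of that sum with
$t_l<j\le t_{l'}$ is less than $\eps$. By \eqref{loss} and induction, it
includes every $j$ in this range. Since $a$ is bounded, \eqref{loss} also shows
that $a(j)$ varies by $O(\eps)$ on $[t_l,t_{l'}]$, if $l$ is large enough.

By Harnack's inequality $u_X(x_j)\lesssim\nu(U_j)$, so Lemma \ref{paths}
applies. For $t_l\le j<j'\le t_{l'}$, the inverse branch from $x_{j'}$ to $x_j$
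lifts to a large ball of the universal cover of $X$. The lift almost does not
expand, and it almost preserves the area of $U_{j'}$. By the Schwarz Lemma it is
close to an isometry. Thus, for any fixed radius and for $l$ large, $f^{j'-j}$
lifts to an almost isometry between the balls of that radius about $x_j$ and
$x_{j'}$.

\smallskip
{\it Step 3: the balls are embedded.}
Fix a large $R$, and then take $l$ large. By the choice of $I$ there is $i>l$
such that the inclusion $X\to X^i$ almost preserves the area of $U_{t_l}$. So it
lifts to an almost isometry on the ball of radius $300R$ about $x_{t_l}$.

Take $l'\gg i$. By Step 2 and \eqref{density}, $f^{t_{l'}-t_l}$ maps this ball
into $B_{C(R)\delta_{l'}}\subset B_{\delta_i}$. By the Maximum Principle, every
loop in the ball is contractible in $X^i$. Since the lifted inclusion is
injective, the ball of radius $100R$ about $x_{t_l}$ is embedded in $X$. The
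same argument applies at time $t_{l'}$. Hence the iterates between these times
are injective on such balls, and the intermediate balls are embedded too (after
decreasing the radius by $1$).

Let $Q$ be the ball of radius $R$ about $x_{t_l}$ in $X$, and let
$Q_j=f^{j-t_l}(Q)$ for $t_l\le j\le t_{l'}$.

\smallskip
{\it Step 4: the sets $Q_j$ have overlap $O(R)$.}
Suppose that $Q_{j_1},\dots,Q_{j_p}$ share a point, with $j_1<\dots<j_p$. As
$l\to\infty$, the maps $f^{j_s-j_1}$ near $x_{j_1}$ converge to commuting
isometries $g_s$ of the hyperbolic plane. For $s>t$, the isometry
$g=g_sg_t^{-1}$ is a limit of iterates of $f$, and it moves the base point by at
most $3R$.

By Proposition \ref{identity}, $g$ is not close to the identity on any unit ball
within distance $10R$ of the base point. By \eqref{R} it has no fixed point
within that distance. It follows that $g$ is hyperbolic, with axis within
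distance $5R$. For otherwise, moving by $4R$ towards its axis or fixed point
would reduce its displacement to $O(e^{-R})$. Its translation length is bounded
below, by Proposition \ref{identity} again. Commuting hyperbolic isometries
share their axis, so $p\lesssim R$.

\smallskip
Finally, sum the analogue of \eqref{loss} for the sets $Q_j$ and the domain
$X^i$. The area of $Q$ in $X^i$ is $\gtrsim e^R$. The area of $Q_{t_{l'}}$ is at
most $C(R)4^{i-l'}\le1$. The total loss is $O(R)$, by Step 4. So
$e^R\lesssim R$, which is false for large $R$.
\end{proof}

Let $r_k=2^{-k}$ for $k\in\Z$. If the orbit of $x$ meets $B_{r_k}$, let
$\tau_k(x)\ge0$ be its first entry time, and put
$$
  \lambda_k(x)=\frac{r_k}{|Df^{\tau_k(x)}(x)|},\qquad
  \Delta_k(x)=D(x,\kappa\lambda_k(x)).
$$
By Proposition \ref{koebe}(2) we can fix $\kappa$ so that $f^{\tau_k(x)}$ maps
$\Delta_k(x)$ univalently and with bounded distortion into $B_{2r_k}$, while the
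earlier images miss $B_{r_k/2}$.

\begin{cor}\label{geometric}
There is $\theta<1$ such that $\lambda_{k+i}(x')\lesssim\theta^i\lambda_k(x)$
for all $i\ge1$ and all $x'\in\Delta_k(x)$ for which the left side is defined.
\end{cor}

\begin{proof}
It suffices to show that $\lambda_{k+i}(y)\lesssim\theta^ir_k$ when
$|y|\le2r_k$. For a large fixed $i_0$ we have $\lambda_{k+i_0}(y)\le r_k/2$.
This follows from Proposition \ref{deep} if $|y|/r_{k+i_0}$ is large, and from
Proposition \ref{koebe}(1) otherwise. Iterate this estimate, and use Proposition
\ref{koebe}(1) for the remainder of $i$ modulo $i_0$.
\end{proof}

\section{Unbounded returns: closing the critical orbit}\label{closing}

\begin{thm}\label{unbounded}
If $c\in\II$ satisfies \eqref{R} and does not have bounded returns, then $c$ has
holes.
\end{thm}

Fix a large absolute constant $K$. A small scale $r$ is {\it bad} if some
pullback $W$ of $B_{Kr}$ satisfies
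$$
   \dist(W,v)\le r^2\qquad\text{and}\qquad\diam W\ge r^2/2 .
$$
Otherwise it is {\it good}. If $r$ is good, then any pullback of $B_{Kr}$ of
positive order that meets $B_r$ lies in $B_{2r}$. If it contains $0$, it lies in
$B_{3r/4}$.

\begin{lemma}\label{bad exist}
There are arbitrarily small bad scales.
\end{lemma}

\begin{proof}
Otherwise $f$ is backward contracting with a large constant, in the sense of
\cite{R,RS}. A rational map without neutral cycles that is backward contracting
with a large enough constant has locally connected Julia set, provided this set
is connected \cite[\S2.2.1]{RS}. A locally connected polynomial Julia set has no
non-degenerate wandering continua \cite{BL}. So the little Julia sets
$J_m\ni0$, whose intersection is a wandering continuum, shrink to a point. Let
$r=\max_{J_m}|z|$. Then $f(J_m)$ contains $v$, has diameter at least $r^2$, and
lies in a pullback of $B_{Kr}$. So $r$ is bad.
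\end{proof}

\begin{lemma}\label{good range}
There are arbitrarily small $\delta$ such that all scales in
$[\delta,K^2\delta]$ are good.
\end{lemma}

\begin{proof}
Take $s\to0$ with $s\Lambda_n\to\infty$, where $n=n(s)$. By Proposition
\ref{koebe}(2), there is $\delta$ with $\delta^2\asymp s/\Lambda_n$ such that
$f^{n-1}$ maps $D=D(v,4K^4\delta^2)$ with bounded distortion into $B_{2s}$, and
the earlier images miss $B_{s/2}$. Note that $\delta/s\to0$.

Consider an orbit that starts in $D$, ends in $B_{K^3\delta}$, and misses
$B_\delta$ before its end. By Propositions \ref{deep} and \ref{koebe}(1), its
derivative from time $n-1$ on is $\gg\delta/s$. So its full derivative is
\begin{equation}\label{large}
   \gg\Lambda_n\delta/s\asymp1/\delta .
\end{equation}

Suppose that $r\in[\delta,K^2\delta]$ is bad. Take a witness $W$ of least order
$m$. If $f^j(W)$ misses $B_\delta$ for all $j<m$, then \eqref{large} gives
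$\diam W=o(\delta^2)$, which is false. Otherwise take the last $j<m$ for which
$f^j(W)$ meets $B_\delta$. By \eqref{large}, $\diam f^{j+1}(W)=o(\delta^2)$. So
$f^j(W)\subset B_{2\delta}\subset B_{Kr}$, contradicting the minimality of $m$.
\end{proof}

By these two lemmas, there are arbitrarily small bad scales $r$ such that all
scales in $(2r,K^2r]$ are good. Fix one, and let $\eta=K^{1.1}r$. Until the end
of this section, implied constants do not depend on $K$.

\begin{lemma}\label{central}
There is $n$ such that $|c_n|\lesssim Kr$, $\Lambda_n\lesssim K/r$, and
$|c_j|>K^{1.3}r$ for $1\le j<n$. The inverse branch $g$ of $f^{n-1}$ that takes
$c_n$ to $v$ is univalent on $B_{K^2r}$.
\end{lemma}

\begin{proof}
Let $W$ be a witness for $r$ of least order $n-1$, and let $W_j=f^{j-1}(W)$. Let
$\hat W_j\supset W_j$ be the corresponding pullbacks of $B_{K^2r}$. If
$0\in\hat W_j$ for some $j<n$, then $W_j\subset B_{Kr}$ because $Kr$ is good.
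This contradicts minimality. So there is a univalent branch
$g:B_{K^2r}\to\hat W_1$. As $\diam W\ge r^2/2$, the Koebe Theorem gives
$|g'(0)|\gtrsim r/K$ and $v\in g(B_{CKr})$. This proves the bounds on $c_n$ and
$\Lambda_n$.

Let $s=K^{1.3}r$. Suppose that $|c_j|\le s$ for some $j<n$, and take the least
such $j\ge1$. Since $0\notin\hat W_j$, the pullback of $B_{CKr}$ that contains
$W_j$ and $c_j$ has diameter $\lesssim s/K$. The scale $2s/K$ is good. So the
pullback $W'\ni v$ of $B_{2s}$ by $f^{j-1}$ has diameter $\lesssim(s/K)^2$. It is
univalent, for an intermediate pullback containing $0$ would lie in $B_s$,
against the choice of $j$. By the Koebe Theorem,
$\diam W\lesssim(s/K)^2/K=K^{-0.4}r^2$, a contradiction.
\end{proof}

\begin{lemma}\label{nice}
There is a simply connected domain $V=-V$ with $B_\eta\subset V\subset B_{2\eta}$
such that the forward orbit of $\partial V$ misses $V$.
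\end{lemma}

\begin{proof}
Let $V_m\ni0$ be the component of $\bigcup_{j\le m}f^{-j}(B_\eta)$. Each
component of $\bigcup_{1\le j\le m}f^{-j}(B_\eta)$ is mapped into $V_{m-1}$ by a
positive iterate. Since $\eta$ is good, induction gives $V_m\subset B_{2\eta}$.
Let $O=\bigcup_jf^{-j}(B_\eta)$ and $V_\infty=\bigcup_mV_m$.

No other component of $O$ surrounds $0$. Indeed, such a component is mapped into
$V_\infty$, so by the Maximum Principle $B_\eta$ would lie in a pullback of
$B_{2\eta}$ of positive order. Hence the outer boundary of $V_\infty$ lies in the
unbounded component of $\C\sm O$, which is forward invariant. Let $V$ be
$V_\infty$ with its holes filled in.
\end{proof}

The first return map to $V$ is even. It has a central branch $F=f^n:U\to V$ of
degree two, and its other branches are univalent. Since $2\eta/K$ is good,
$U\subset B_{2\eta/K}$. So, as $K\to\infty$, the set $U\cup\{c_n\}$ shrinks to
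the center of $V$, and $g$ becomes affine on $V$. In the next proof, $o(1)$
refers to $K\to\infty$.

\begin{proof}[Proof of Theorem \ref{unbounded}]
Identify $(V,0)$ with $(\D,0)$ by a Riemann map, which is odd. Let
$w_n=O(K^{-0.1})$ correspond to $c_n$. For a Beltrami form $\mu$ on $V$, let
$[\mu]$ be its class in the Bers embedding of the universal Teichm\"uller space.
The map $\mu\mapsto[\mu]$ is holomorphic and bounded. Its derivative at $0$ has a
bounded right inverse, and the norm of this derivative on $\mu$ is comparable to
$\sup|\int\mu q|/\|q\|_1$, taken over integrable holomorphic $q$ on $V$.

\smallskip
{\it Step 1: an equation for a pseudo-conjugacy.}
Let $\varphi_\zeta(w)=w+\zeta\chi(w)$, where $\chi$ is a fixed bump function that
is supported in $\frac12\D$ and equals $1$ on $\frac14\D$. Let $\mu_\zeta$ be its
Beltrami form. Let $\beta$ range over even Beltrami forms supported in
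$\D\sm\frac12\D$. Then $[\beta+\mu_\zeta]=[\beta]$.

Let $g_i:V\to V$ run over the identity and all compositions of inverses of
non-central branches. The sets $g_i(U)$ are disjoint. For a form $\alpha$ on
$U$, let $\ext\alpha=\sum_i(g_i)_*\alpha$. We will solve the equation
$$
   \Phi(\beta,\zeta):=[\beta]-[\ext F^*(\beta+\mu_\zeta)]=0 .
$$
Both terms are even, $\Phi$ is holomorphic and bounded, and $\Phi(0,0)=0$.

The derivative of $\beta\mapsto[\beta]$ at $0$ still has a bounded right inverse
on even classes. Indeed, by Stokes' formula on the circles $|w|=t$ with
$0.6<t<0.7$, a form supported in $\frac12\D$ defines the same functional as a
form of comparable norm supported in that annulus.

We claim that the $\beta$-derivative of the second term at $(0,0)$ is $o(1)$.
Let $q$ be integrable and holomorphic on $V$, and let $M_i$ be the supremum of
$|q|$ on the unit hyperbolic ball about $g_i(0)$. On $U$, the differential
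$g_i^*q$ differs from a constant by $o(1)M_i|g_i'(0)|^2$. Since the $g_i(U)$ are
disjoint, the mean value inequality gives
$\sum_iM_i\area g_i(U)\lesssim\|q\|_1$. Hence
$$
  \Big|\int q\,\ext\alpha\Big|\lesssim
  \Big(\frac{|\int_U\alpha|}{\area U}+o(1)\|\alpha\|_\infty\Big)\|q\|_1 .
$$
For $\alpha=F^*\beta$ we have $\int_U\alpha=\int_V\beta\,F_*(dz^2)$. On the
support of $\beta$,
$$
   F_*(dz^2)=\frac{g'(z)^2}{2(g(z)-v)}\,dz^2=(1+o(1))\frac{g'(0)}{2z}\,dz^2 .
$$
The main term is odd, $\beta$ is even, and $|g'(0)|\eta\asymp\area U$. This
proves the claim.

By the Implicit Function Theorem there is a holomorphic solution
$\beta(\zeta)$, with $\beta(0)=0$ and small norm, on a disk $|\zeta|<\zeta_0$ of
absolute radius.

\smallskip
{\it Step 2: the family of polynomials.}
Spread $\beta(\zeta)+\mu_\zeta$ by the first landing map to $V$, and extend it by
zero to a form $\mu$ on $\C$. Then $f^*\mu=\mu$ outside $V$. Let
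$\alpha=F^*(\beta+\mu_\zeta)$. On $U$, the form $f^*\mu$ equals $\alpha$. On each
non-central return domain, $f^*\mu$ is the pullback of $\mu|V$, while
$\ext\alpha$ is the pullback of the equivalent form $\ext\alpha$. By Bers' Gluing
Lemma, $[f^*\mu|V]=[\ext\alpha]=[\mu|V]$.

Let $h$ and $\tilde h$ integrate $\mu$ and $f^*\mu$, normalized as $z+o(1)$ at
infinity. By the Gluing Lemma they agree outside $V$. The map $\tilde h$ is odd,
and $h\circ f\circ\tilde h^{-1}=f_{c(\zeta)}$, where $c(\zeta)$ is holomorphic
and $c(0)=c$. The first $n$ points of the new critical orbit are the $h(c_j)$.

On $V$ we have $h=\Theta\circ\varphi_\zeta$, where $\Theta$ has Beltrami form
$\beta$ and odd boundary values. So $\Theta$ is odd, and it is conformal on
$\frac12\D$. Thus $h(c_n)=\Theta(w_n+\zeta)$, and
$$
   Df^n_{c(\zeta)}(c(\zeta))=(w_n+\zeta)H(\zeta)
$$
with $H$ holomorphic. By the Koebe Theorem, $|H|$ is comparable to
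$(\diam\tilde h(V)/\diam\tilde h(U))^2$. For $\zeta=0$ this ratio is
$\asymp\eta\Lambda_n\lesssim K^{2.1}$. So $1\lesssim|H|\le K^C$ by quasisymmetry,
and $|H'/H|\lesssim\log K$ near $0$.

It follows that $(w_n+\zeta)H(\zeta)$, and hence $c(\zeta)$, is univalent on the
disk $|\zeta|<\kappa/\log K$. For large $K$, the point $-w_n$ lies in the inner
half of this disk. If $|w_n+\zeta|\le K^{-2C}$, then $Df^n_{c(\zeta)}(c(\zeta))$
is small. The return map is a univalent function of $z^2$, so in that case it
maps a small disk about $0$ into itself and has an attracting fixed point.

By the Koebe Theorem for $c(\zeta)$, we obtain a disk of hyperbolic parameters
whose radius is at least $\kappa(K)$ times its distance from $c$. As $r\to0$, the
periods $n$ tend to infinity, so the radii tend to $0$.
\end{proof}

\section{Bounded returns}\label{bdd}

\begin{thm}\label{bounded}
The parameters $c\in\II$ that satisfy \eqref{R} and \eqref{B} form a null set.
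\end{thm}

Constants may now depend on $C_0$ as well. Let $\OO=\{c_j:j\ge1\}$,
$P=\overline\OO$, and $n_k=n(r_k)$. We consider levels $k\ge k_0$, where $k_0$ is
large.

\subsection{The postcritical set}

\begin{lemma}\label{visits}
For each $K$, there are boundedly many $j\le n_k$ with $c_j\in B_{Kr_k}$, and
they satisfy $\Lambda_j\asymp1/r_k$. Moreover $|c_{n_k}|\asymp r_k$, and
$\lambda_k(c_j)\asymp\Lambda_jr_k^2$ for all $1\le j\le n_k$.
\end{lemma}

\begin{proof}
The upper bound for $\Lambda_j$ follows from \eqref{B} and Proposition
\ref{koebe}(1). If $\Lambda_jr_k$ were small, then by Proposition \ref{koebe}(2)
the map $f^j$ would send $B_{3Kr_k}$ into $B_{2Kr_k}$. This gives the lower
bound. The number of such $j$ is bounded by Corollary \ref{finite}(1), applied
near $v$. If $n_k=n_{k'}$, then $1/r_k\asymp\Lambda_{n_k}\asymp1/r_{k'}$. Hence
$|c_{n_k}|\asymp r_k$. Finally, $\lambda_k(c_j)=r_k\Lambda_j/\Lambda_{n_k}$.
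\end{proof}

\begin{lemma}\label{postcritical}
There is $L$ such that the following hold for all $y\in\OO$.
\begin{enumerate}
\item The disk $\Delta_k(y)$ contains a point $c_j$ with $j\le n_{k+L}$ and
$\lambda_{k+L}(c_j)\asymp\lambda_k(y)$.
\item $\lambda_{k+1}(y)\asymp\lambda_k(y)$ and $n_{k+1}\lesssim n_k$.
\item If $y\in B_{r_k}$, then $\lambda_k(f(y))\asymp r_k^2$, and the first return
time of $y$ to $B_{r_k}$ is $\asymp n_k$. In particular, $n_{k+i}\ge2n_k$ for
some fixed $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n_{l-1}<j\le n_l$. Apply Lemma \ref{cells} with
$A_0=\{c_2,\dots,c_{n_{l-1}}\}$, $x_1=c_{n_{l-1}+1}$ and $\delta=r_l$. Its
hypotheses hold by Lemma \ref{visits}. We obtain $j'<j$ with
$$
   |c_j-c_{j'}|\lesssim\lambda_l(c_j).
$$
Call $c_{j'}$ the {\it parent} of $c_j$. As there are no attracting cycles,
$\lambda_l(c_{j'})\lesssim\lambda_l(c_j)$.

Fix a large $m$. Suppose that the critical orbit misses $B_{r_{l-m}}$ at the
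times in $[j',j)$. Then the branch from $c_j$ to $c_{j'}$ is univalent on a disk
of radius $\asymp\lambda_{l-m}(c_j)\gtrsim\theta^{-m}\lambda_l(c_j)$. So
Corollary \ref{finite}(2) gives
$\lambda_l(c_{j'})\le(1-\kappa)\lambda_l(c_j)$. By Lemma \ref{visits}, this
applies to all but boundedly many steps in a chain of successive parents. Hence
the chain from $c_j$ reaches an index at most $n_{l-1}$ after travelling a
distance $\lesssim\lambda_l(c_j)$.

Start from $y$, and repeat this level by level until the index $j$ is at most
$n_{k+L}$. By Corollary \ref{geometric}, as long as we stay in $\Delta_k(y)$,
level $l$ contributes a distance $\lesssim\theta^{l-k}\lambda_k(y)$. So for large
$L$ we do stay in $\Delta_k(y)$, and $|c_j-y|\lesssim\theta^L\lambda_k(y)$. Let
$\tau=\tau_k(y)$. Then $c_{j+\tau}\in B_{2r_k}$ and $j+\tau\le n_{k+L}$. By Lemma
\ref{visits}, $\Lambda_j|Df^\tau(y)|\asymp1/r_k$. This proves (1).

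For large $L$, the point $c_j$ constructed for level $k+1$ also lies in
$\Delta_k(y)$. The last estimate then holds for both $\tau_k(y)$ and
$\tau_{k+1}(y)$, which gives the first part of (2). We have also seen that
$\tau_k\le n_{k+L}$ on $\OO$. The critical orbit visits $B_{r_k}$ boundedly many
times before time $n_{k+L+1}$, so $n_{k+L+1}\lesssim n_{k+L}$.

In (3), we have $f(y)\in\Delta_{k-m}(v)$ for a fixed large $m$. So the return
time is at least $n_{k-m}\gtrsim n_k$, and it is at most $n_{k+L}+1$. By
Proposition \ref{koebe}(1), $\lambda_{k-m-1}(f(y))\gtrsim r_k^2$, and (2) gives
the lower bound for $\lambda_k(f(y))$. The upper bound holds because there are no
attracting cycles. The last assertion follows, since the number of visits to
$B_{r_k}$ up to time $n_{k+i}$ is $\gtrsim i$.
\end{proof}

In \S\ref{copies} and \S\ref{relations} the map $f$ is fixed, and constants may
depend on it. Note that $n_k\le C^k$, and that $\lambda_k(x)\lesssim\theta^k$ for
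bounded $x$.

\subsection{Copies of the critical point}\label{copies}

A {\it copy} is the image $g(B_{r_k})$ under a univalent branch $g$ of $f^{-t}$.
Its {\it size} is $r_k|g'(0)|$, and its {\it cost} is $t+n_k$.

\begin{lemma}\label{on P}
The set $P$ is uniformly perfect. Every small disk $D(y,\delta)$ with $y\in P$
contains a copy of size $\asymp\delta$ and cost at most $\delta^{-C}$.
\end{lemma}

\begin{proof}
By Lemma \ref{postcritical} and Corollary \ref{geometric}, there are
$k\lesssim\log(1/\delta)$ and $j\le n_k$ such that $c_j\in D(y,\delta/2)$ and
$\lambda_k(c_j)$ is a small but definite multiple of $\delta$. For a fixed large
$m$, the point $c_{j+n_{k+m}}$ is at distance $\asymp\lambda_k(c_j)$ from $c_j$.
So $P$ is uniformly perfect.

The branch that takes $c_{n_k}$ to $c_j$ is univalent on $B_{r_k}$, which
contains none of $c_1,\dots,c_{n_k-1}$. It is also univalent on
$D(c_{n_k},\kappa r_k)$. By the Koebe Theorem, its restriction to $B_{r_{k+1}}$
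gives the required copy.
\end{proof}

Let $X=\C\sm P$ and $d(x)=\dist(x,P)$. Then $\rho_X\asymp1/d$ on bounded sets. If
$d(x)$ is small, choose $y\in\OO$ with $|x-y|\le(1+d(x))d(x)$, and choose $k$
with $\lambda_k(y)\asymp d(x)$. We call $k$ the {\it level} of $x$. All other
points of $X$ are given level $k_0$. We will use the following observation twice.

\smallskip
$(*)$ {\it If $f^j$ maps $D(x,\delta)$ univalently into $X$, and $x_j$ has large
level $k$, then $\lambda_{k-C}(x)\gtrsim\delta$.}
\smallskip

Indeed, $f^j$ maps $D=D(x,\kappa\delta)$ into $\Delta_{k-C+1}(y)$, where $y$ is
the point chosen for $x_j$. So a further iterate maps $D$ univalently into
$B_{r_{k-C}}$. At the first entry time of $x$ to that disk, the image of $D$
either lies in the disk or omits $0$. In both cases the derivative at $x$ is
$\lesssim r_k/\delta$.

\begin{lemma}\label{off P}
Let $x\in X\cap B_{200}$ have level $k$. Within bounded hyperbolic distance of
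$x$ in $X$ there are a point of $f^{-t}(P)$ with $t\lesssim n_k$, and a copy of
size $\asymp d(x)$ and cost at most $C^k$.
\end{lemma}

\begin{proof}
It suffices to treat small $d(x)$, since other points can be moved towards $P$
along a segment. Suppose that the statement fails, for larger and larger
constants, along a sequence with $d(x)\to0$. Rescale the source plane at $y$ by
$d(x)$, and the target plane at $0$ by $r_k$. Let $P_\infty$ and $P'_\infty$ be
the limits of $P$ in these planes. Let $\Omega$ be the component of
$\C\sm P_\infty$ that contains $x$. Then $y\in\partial\Omega$.

Fix $s$, and let $t_s$ be the time of the $s$-th visit of $y$ to $B_{r_k}$. By
Lemma \ref{postcritical}, $t_s\asymp sn_k$ for $s\ge2$, and $f^{t_s}$ converges
near $y$ to a non-constant map $F$. Let $D\ni y$ be the largest domain on which
these maps are locally bounded. By the Maximum Principle it is simply connected.
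By Lemma \ref{visits}, the critical values of $f^{t_s}$ converge to a discrete
set $V_\infty$.

Suppose that $F$ maps a point of $D\cap\Omega$ into $P'_\infty$. Since
$P'_\infty$ is perfect, we can take a non-critical such point. Pulling back a
point of $P$, and a copy from Lemma \ref{on P}, we get the conclusion of the
lemma. So we may assume that $F(D\cap\Omega)$ misses $P'_\infty$.

We claim that $\Omega\subset D$. Otherwise, Brownian motion started in
$D\cap\Omega$ leaves this set at a point of $\Omega\cap\partial D$ with positive
probability, because $D$ is simply connected. The image of the path under $F$ is
a time-changed Brownian path that misses the non-polar set $P'_\infty$. So it
almost surely has finite duration, and its closure misses $V_\infty$. By the
Koebe Theorem, the inverse branches converge along this closed path, up to and
including its endpoint. So the exit point belongs to $D$, a contradiction.

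Hence, for every fixed $s$, the map $f^{t_s}$ eventually sends $D(x,d(x)/2)$ into
$X$. So do all $f^j$ with $j\le t_s$. These maps expand the hyperbolic metric of
$X$. By the Schwarz and Koebe Theorems, they are univalent on
$D(x,\kappa d(x))$, and $|Df^j(x)|d(x)\asymp d(x_j)$.

By $(*)$ and Corollary \ref{geometric}, all the points $x_j$ have level at most
$k+C$, with $C$ independent of $s$. By Lemma \ref{postcritical}(1), the disks
$D(x_j,d(x_j))$ fall into $O(\sum_{l\le k+C}n_{l+L})=O(n_k)$ classes, such that
the disks in one class have comparable sizes and lie at comparable distances. For
large $s$, some class contains many of the $t_s\asymp sn_k$ disks. This
contradicts Corollary \ref{finite}(1).
\end{proof}

\begin{lemma}\label{everywhere}
Every small disk $D(x,\delta)$ with $|x|\le5$ contains either a copy of size
$\asymp\delta$ and cost at most $\delta^{-C}$, or a disk of radius $\asymp\delta$
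that leaves $B_5$ in time at most $\delta^{-C}$.
\end{lemma}

\begin{proof}
We may assume that $x$ escapes to infinity. Put $\delta_j=\delta|Df^j(x)|$ and
$e_j=\delta_j\rho_X(x_j)$. The sequence $e_j$ is non-decreasing, and
$e_0\gtrsim\delta$. Fix a large $R$. If $e_0\ge R$, apply Lemma \ref{on P}.
Otherwise, let $j$ be the first time at which $e_{j+1}\ge R$ or $|x_{j+1}|>10$.

For $i\le j$, the map $f^i$ sends $D(x,\kappa\delta)$ univalently into $X$. By
$(*)$, the level of $x_i$ is $O(\log(1/\delta))$. By Lemma \ref{off P} and the
Schwarz Lemma, $e_i$ grows by a definite factor within time $\delta^{-C}$. Hence
$j\le\delta^{-C}$.

If $e_{j+1}<R$, then $|x_{j+1}|>10$, and the pullback of
$D(x_{j+1},\kappa\delta_{j+1})$ gives the second alternative. Now fix $R'\gg R$.
If $R\le e_{j+1}\le R'$, pull back the copy that Lemma \ref{off P} provides near
$x_{j+1}$. Inverse branches have bounded distortion along paths of bounded
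length in $X$. So the new copy has size $\asymp\delta$, and lies within
$O(\delta/R)$ of $x$.

Finally let $e_{j+1}>R'$. We have $f^{-1}(P)=P\cup-P$ and $0\in P$, so
$\dist(x_j,P\cup-P)\asymp\delta_j/e_{j+1}$. The disk $D(x_j,\kappa\delta_j)$
misses $P$, because $e_j<R$. Its center is very close to $-P$. By Lemma
\ref{on P} and symmetry it contains a copy of size $\asymp\delta_j$. Since
$\delta_j\gtrsim\delta\,d(x_j)\ge\delta^C$, the cost of this copy is at most
$\delta^{-C}$. Pull it back by $f^j$.
\end{proof}

\subsection{Critical relations are polynomially close}\label{relations}

Let $\varrho_N$ be the distance from $c$ to the nearest parameter at which two of
the points $c_0=0,c_1,\dots,c_N$ coincide.

\begin{prop}\label{radii}
There is $\gamma>0$ such that $\varrho_N\lesssim N^{-\gamma}$.
\end{prop}

\begin{proof}
The points $c_0,\dots,c_N$ move holomorphically over $D(c,\varrho_N)$. Extend
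this motion by the $\lambda$-lemma, differentiate it, and cut off. We get a vector
field $\xi_0$ supported in $B_4$, with $\xi_0(c_i)=dc_i/dc$ for $i\le N$, and
$\|\bar\partial\xi_0\|_\infty\lesssim1/\varrho_N$. Define
$$
   \xi_{j+1}(z)=\frac{\xi_j(f(z))-1}{2z}.
$$
By induction, for $j<N$ the field $\xi_j$ is continuous, vanishes at infinity,
and satisfies $\xi_j(c_i)=dc_i/dc$ for $i\le N-j$. Moreover,
$\bar\partial\xi_j=(f^j)^*\bar\partial\xi_0$. Let $\mu$ be the average of
$\bar\partial\xi_j$ over $N/2\le j<N$, divided by $\|\bar\partial\xi_0\|_\infty$.
Since $\xi_j(v)=1$, the Cauchy formula gives
\begin{equation}\label{cauchy}
   \varrho_N\lesssim\Big|\int\frac{\mu(z)}{v-z}\Big| .
\end{equation}
Also $|\mu|\le1$, $\|(f^t)^*\mu-\mu\|_\infty\lesssim t/N$, and $\mu$ vanishes at
all points that leave $B_5$ by time $N/2$.

Let $Q$ be a dyadic square of small side $\delta\ge\delta_N:=N^{-\beta}$, where
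$\beta>0$ is small. We claim that
\begin{equation}\label{twist}
   \int_Q\mu=\int_Q\varphi\mu+O(N^{-1/2})\area Q,\qquad
   \int_Q|\varphi|\le(1-\kappa)\area Q ,
\end{equation}
for some function $\varphi$ whose variation is bounded after rescaling $Q$ to
unit size. This is clear if a definite part of $Q$ leaves $B_5$ by time $N/2$.

Otherwise, by Lemma \ref{everywhere}, $Q$ contains a copy $g(B_{r_k})$ of size
$\asymp\delta$ and cost at most $N^{1/2}$. Let $F=f^{n_{k+2}}$ and
$\psi=g\circ F\circ g^{-1}$. The map $\psi$ sends a definite neighborhood of
$g(0)$ into $Q$, and $\psi^*\mu=\mu+O(N^{-1/2})$ there. By Lemma \ref{visits},
$\psi$ has a uniformly non-degenerate critical point at $g(0)$, and moves this
point by a distance $\asymp\delta$. So there is a square $S$ of side
$\asymp\delta$ on which $\psi$ is univalent, such that
$S\cap\psi(S)=\emptyset$ and $|1+(\psi')^2|\le1$ on $S$. Since
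$\int_{\psi(S)}\mu=\int_S(\psi')^2\,\psi^*\mu$, we can take
$$
   \varphi=1_{Q\sm\psi(S)}+(\psi')^2\,1_S .
$$

Let $m(\delta)$ be the supremum of the moduli of the averages of $\mu$ over
dyadic squares of side $\delta$. Approximate $\varphi$ by its averages over
squares of side $2^{-i}\delta$. Consecutive approximations differ by
$O(2^{-i})\area Q$ in $L^1$. So \eqref{twist} gives, for any $I$,
$$
   m(\delta)\le(1-\kappa)\,m(2^{-I}\delta)
       +C\sum_{i>I}2^{-i}m(2^{-i}\delta)+CN^{-1/2}.
$$
Fix a large $I$, and then a small $\alpha>0$. The bound
$m(\delta)\le(\delta_N/\delta)^\alpha$ is trivial for $\delta\le\delta_N$. For
large $N$ it follows by induction for all small $\delta$. Expanding $1/(v-z)$
over dyadic squares in the same way, we see that the right side of
\eqref{cauchy} is $O(\delta_N^\alpha)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bounded}]
It suffices to consider the set $E$ of parameters with given $\eps_0$ and $C_0$,
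and with a given bound for $n_{k_0}$. The constants in Lemmas \ref{visits} and
\ref{postcritical} are uniform on $E$. Suppose that $c\in E$ is a density point
of $E$.

By Proposition \ref{radii}, there is $a<1$ such that $\varrho_{2N}\le a\varrho_N$
for infinitely many $N$. For these $N$, the closed disk of radius $a\varrho_N$
about $c$ contains a parameter $c'$ whose critical orbit satisfies $c'_i=c'_j$
for some $0\le i<j\le2N$. By density there is $c''\in E$ with
$|c''-c'|=o(\varrho_N)$.

Extend the motion of $c_0,\dots,c_N$ over $D(c,\varrho_N)$ to the plane, and lift
it by the dynamics. We obtain $(1+o(1))$-quasiconformal maps $h_t$,
$0\le t\le N/2$, such that
$$
   f_{c'}^t\circ h_t=h_0\circ f_{c''}^t,\qquad
   h_t(c''_i)=c'_i\quad\text{for }0\le i\le N/2 .
$$
Choose $k$ so that, for $f_{c''}$, we have $n_k\asymp N$, while all the return
times in Lemma \ref{postcritical}(3), and $n_k$ itself, are at most $N/2$.
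Rescale the two dynamical planes so that $c''_{n_k}$ and $c'_{n_k}$ become $1$.
Then all the $h_t$ tend to the identity, uniformly in the spherical metric.

Let $t_1<t_2<\cdots$ be the times at which the critical orbit of $f_{c''}$ visits
$B_{r_k}$. We may assume that the rescaled points $c''_{t_s}$ converge to points
$z_s$. By Lemma \ref{visits}, every $z_s$ is non-zero, and $\inf_s|z_s|=0$. By
Lemma \ref{postcritical}(3), the return map from one visit to the next converges
on a definite disk about $z_s$, and the intermediate images of this disk miss
$B_{r_k/2}$.

Using the maps $h_t$ and induction on $s$, we conclude that $c'_{t_s}\to z_s$,
and that the points $c'_i$ at the times between visits stay a definite distance
from $0$. Only boundedly many visits occur by time $2N$. So
$\min_{1\le i\le2N}|c'_i|$ is bounded below. But every later point of the
critical orbit of $f_{c'}$ is one of $c'_1,\dots,c'_{2N}$. This contradicts
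$\inf_s|z_s|=0$.
\end{proof}

\subsection{Proof of the Area Theorem and final remarks}

Almost every $c\in\II$ is a density point of $\II$, so it has no holes. By
Theorems \ref{neutral} and \ref{unbounded}, it satisfies \eqref{R} and \eqref{B}.
By Theorem \ref{bounded}, $\area\II=0$. By \cite[Theorem 1.3]{ALS}, almost every
$c\in\C$ is hyperbolic. No hyperbolic parameter lies on $\partial\MM$, so
$\area\partial\MM=0$. \qed

\smallskip
$\bullet$ A set of full measure is dense. So the theorem implies that
hyperbolic maps are dense in the quadratic family, and that the area of $\MM$ is
the sum of the areas of its hyperbolic components.

\smallskip
$\bullet$ The argument does not prove that $\MM$ is locally connected. A null
set may still contain non-trivial combinatorial classes.

\smallskip
$\bullet$ Only the quadratic family has been treated here, and no claim is made
about higher degrees.

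\end{document}
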